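\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Transference with unboundedly many colours]{A transference principle for colourings with unboundedly many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The transference theorems of Conlon and Gowers and of Schacht, and the container method, carry Ramsey-type results over to sparse random sets when the number of colours is bounded. Canonical Ramsey theorems allow arbitrarily many colours, and they have so far been transferred case by case, for instance by Kam\v{c}ev and Schacht for cliques in random graphs.

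We prove a general transference principle that needs no bound on the number of colours. Under the codegree hypothesis of the container theorem, and with no logarithmic loss in the density, every colouring of a sparse random set has a dense model with nearly the same distribution of colour patterns. This remains true when colours are replaced by points of $\RR^d$, and equality of colours by arbitrary polynomial inequalities.

Consequently, every semialgebraic Ramsey theorem for complete hypergraphs or for grids holds in their random subsets at the usual density. This covers the canonical Gallai--Witt theorem in its density form, Leeb's theorem on canonical orderings, and the Erd\H os--Rado theorem. The proof uses neither containers nor earlier transference results.
\end{abstract}

\maketitle

\section{Introduction}

Many results of Ramsey theory survive when their ground set is thinned out at random. For a $u$-uniform hypergraph $H$ with at least two edges put
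\[
m_u(H)=\max\Big\{\frac{e(H')-1}{v(H')-u}\colon H'\subseteq H,\ e(H')\ge2\Big\}.
\]
R\"odl and Ruci\'nski~\cite{RR} proved that, for a graph $H$ containing a cycle and for fixed $r\ge2$, the density $n^{-1/m_2(H)}$ is the threshold at which every $r$-colouring of the edges of $G(n,p)$ starts to contain a monochromatic $H$. Their upper bound is now understood as one instance of a general principle, which applies equally to hypergraphs, to arithmetic configurations and to density theorems. This principle is due to Conlon and Gowers~\cite{CG}, Schacht~\cite{S}, and Friedgut, R\"odl and Schacht~\cite{FRS}. It also follows from the container theorems~\cite{BMS,ST}.

In these results the number of colours is fixed, and the required density grows with it. They therefore do not apply directly to \emph{canonical} Ramsey theorems, which concern arbitrary colourings or arbitrary orderings. We recall three such theorems.

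All hypergraphs below have ordered vertex sets, all copies preserve the order, and edges are written as $e=\{e_1<\dots<e_u\}$. An edge colouring $\varphi$ is \emph{canonical} if there is a set $I\subseteq[u]$ such that $\varphi(e)=\varphi(e')$ holds exactly when $e_i=e'_i$ for all $i\in I$. A linear ordering of the edges is \emph{canonical} if, for some permutation $\pi$ of $[u]$ and some signs $s_i\in\{-1,1\}$, it is the lexicographic ordering of the vectors $(s_1e_{\pi(1)},\dots,s_ue_{\pi(u)})$.

A \emph{homothetic copy} of a finite set $F\subseteq\ZZ^t$ is a set $z+hF$ with $z\in\ZZ^t$ and $h\in\NN$. It is \emph{canonically coloured} if there is a linear subspace $U\subseteq\RR^t$ such that, for $x,y\in F$, the points $z+hx$ and $z+hy$ have the same colour exactly when $x-y\in U$.

\begin{thm}\label{t:dense}
Let $u,\ell,t\in\NN$, let $F\subseteq\ZZ^t$ be finite, and let $N$ be sufficiently large.
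\begin{enumerate}[label=\upshape(\alph*)]
\item \textup{(Erd\H os \& Rado~\cite{ER})} Every colouring of the edges of $K_N^{(u)}$ is canonical on some copy of $K_\ell^{(u)}$.
\item \textup{(Leeb, see~\cite{NPRV,RRSSS})} Every linear ordering of the edges of $K_N^{(u)}$ is canonical on some copy of $K_\ell^{(u)}$.
\item \textup{(Deuber, Graham, Pr\"omel \& Voigt~\cite{DGPV})} Every colouring of $[N]^t$ contains a canonically coloured homothetic copy of $F$.\qed
\end{enumerate}
\end{thm}

Our starting point is the following random version of part~(a) for graphs~\cite{KS}. As usual, a.a.s.\ means with probability tending to one as $n\to\infty$.

\begin{thm}[Kam\v{c}ev \& Schacht]\label{t:KS}
For every $\ell\ge4$ there is $C>0$ such that, for $p\ge Cn^{-2/(\ell+1)}$, a.a.s.\ every colouring of the edges of $G(n,p)$ is canonical on some copy of $K_\ell$.\qed
\end{thm}

Kam\v{c}ev and Schacht asked for extensions to other ordered graphs and to hypergraphs. Alvarado, Kohayakawa, Morris and Mota treated colourings from bounded lists~\cite{AKMM1} and, up to a logarithmic factor, even cycles~\cite{AKMM2}. Together with Ortega they obtained a sparse canonical van der Waerden theorem~\cite{AKMMO}, and canonical Rado thresholds are studied in~\cite{LWWY}. Each of these works concerns a particular family of configurations. We prove a principle that transfers dense theorems of this kind as black boxes, whatever the configuration and whatever the list of canonical patterns.

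Let $X$ be a finite set, and let $X_p$ contain each element of $X$ independently with probability $p$. A \emph{$k$-system} on $X$ is a probability measure $\nu$ on the tuples $\bx=(x_1,\dots,x_j)$ of distinct elements of $X$ with $1\le j\le k$. We write $|\bx|=j$, and we treat $\bx$ as a set when its order is irrelevant. The system is \emph{$(K,q)$-spread} if
\begin{equation}\label{e:spread}
\nu\big(\{\bx\colon J\subseteq\bx\}\big)\le\frac{Kq^{|J|-1}}{|X|}
\qquad\text{for every non-empty }J\subseteq X.
\end{equation}
For the uniform measure on the edges of a hypergraph, this is the codegree hypothesis of the container theorem in~\cite{BMS}.

A map from $\RR^s$ to a finite set has \emph{complexity at most $D$} if its value is determined by the signs, in $\{-,0,+\}$, of at most $D$ real polynomials of degree at most $D$. A set is \emph{semialgebraic} if its indicator function has finite complexity. A \emph{$(d,m,D)$-test} assigns to every tuple $\bx$ a map $f_\bx\colon(\RR^d)^{|\bx|}\to[m]$ of complexity at most $D$. A \emph{labelling} of a set is a map $\sigma$ from it to $\RR^d$, and $f_\bx(\sigma)=f_\bx(\sigma(x_1),\dots,\sigma(x_j))$ is the \emph{pattern} of $\bx$.

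Let $\be_1,\dots,\be_m$ be the standard basis of $\RR^m$. The \emph{profiles} of a labelling $\sigma$ of $X_p$ and of a labelling $\sigma'$ of $X$ are the vectors
\[
\Lambda_p(\sigma)=\sum_{\bx\subseteq X_p}\nu(\bx)\,p^{-|\bx|}\,\be_{f_\bx(\sigma)}
\qquad\text{and}\qquad
\Lambda(\sigma')=\sum_{\bx}\nu(\bx)\,\be_{f_\bx(\sigma')}.
\]
They list the normalised frequencies of the patterns. Our main result says that a sparse random set has essentially no profiles other than those of the whole set.

\begin{thm}\label{t:main}
For all $k,d,m,D\in\NN$, $K\ge1$ and $\eps>0$ there is $C>0$ with the following property. Let a $(K,q)$-spread $k$-system on $X$ and a $(d,m,D)$-test be given, and let $Cq\le p\le1$. Then, with probability at least $1-C/(p|X|)$, for every labelling $\sigma$ of $X_p$ there is a labelling $\sigma'$ of $X$ such that
\[
\|\Lambda_p(\sigma)-\Lambda(\sigma')\|_1\le\eps.
\]
\end{thm}

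For a bounded number of labels, statements of this type go back to Conlon and Gowers~\cite{CG}; see also the recent work~\cite{ABLM}. What is new is that the labels are unrestricted.

The basic case is $d=1$, with $f_\bx$ recording which entries of $\bx$ have equal labels. Then the theorem says that \emph{every colouring of $X_p$, with any number of colours, has nearly the same distribution of colour patterns as some colouring of $X$}. Recording the relative order of the labels instead gives the same statement for linear orderings. The dense model is an actual labelling, so any theorem about colourings or orderings of $X$ can be applied to it.

We give two general consequences. For an ordered $u$-uniform hypergraph $H$, call a set $\cP\subseteq(\RR^d)^{E(H)}$ \emph{unavoidable} if, for some $N$, every labelling of the edges of $K_N^{(u)}$ contains a copy of $H$ whose labels lie in $\cP$. We write $G^{(u)}(n,p)$ for the binomial random $u$-uniform hypergraph on $[n]$.

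\begin{thm}\label{t:hyper}
Let $u\ge2$, let $H$ be an ordered $u$-uniform hypergraph in which some two edges intersect, and let $\cP\subseteq(\RR^d)^{E(H)}$ be semialgebraic and unavoidable. There are $\delta,C>0$ such that, for $p\ge Cn^{-1/m_u(H)}$, the following holds a.a.s. If $G\subseteq G^{(u)}(n,p)$ has at least $(1-\delta)p\binom nu$ edges, then every labelling of $E(G)$ contains a copy of $H$ whose labels lie in $\cP$.
\end{thm}

\begin{cor}\label{c:canon}
For $H$ as above there is $C>0$ such that, for $p\ge Cn^{-1/m_u(H)}$, the following holds a.a.s. For every colouring and every linear ordering of the edges of $G^{(u)}(n,p)$ there is a copy of $H$ on which both are canonical.
\end{cor}

Non-linear patterns are allowed as well. For example, map the edges of $G(n,p)$ to points of the plane in general position, where $\ell\ge4$ and $p\ge Cn^{-2/(\ell+1)}$. Then in some $K_\ell$ the edges $vw$ with $w>v$ are mapped to points in convex position, for each vertex $v$. The required unavoidability follows from Ramsey's theorem, applied to the orientation of the images of $va,vb,vc$ for $v<a<b<c$.

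As in~\cite{KS}, deleting a few edges gives sparse hosts. For canonical colourings of graphs, see also~\cite{ABRRSS}.

\begin{cor}\label{c:folkman}
Let $u\ge2$ and $\ell\ge u+2$, and let $\cP$ be semialgebraic and unavoidable for $K_\ell^{(u)}$. There is an ordered $u$-uniform hypergraph in which distinct copies of $K_\ell^{(u)}$ share at most $u$ vertices, and in which every labelling of the edges contains a copy of $K_\ell^{(u)}$ whose labels lie in $\cP$.
\end{cor}

For a finite set $F\subseteq\ZZ^t$, call $\cP\subseteq(\RR^d)^F$ \emph{unavoidable} if, for some $N$, every labelling of $[N]^t$ contains a homothetic copy of $F$ whose labels lie in $\cP$.

\begin{thm}\label{t:grid}
Let $F\subseteq\ZZ^t$ have $k\ge3$ points, let $\cP\subseteq(\RR^d)^F$ be semialgebraic and unavoidable, and let $\alpha>0$. There is $C>0$ such that, for $p\ge Cn^{-1/(k-1)}$, the following holds a.a.s. If $A\subseteq([n]^t)_p$ and $|A|\ge\alpha pn^t$, then every labelling of $A$ contains a homothetic copy of $F$ whose labels lie in $\cP$.

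In particular, a.a.s.\ every colouring of every such set $A$ contains a canonically coloured homothetic copy of $F$.
\end{thm}

The densities in Theorems~\ref{t:hyper} and~\ref{t:grid} are optimal in order of magnitude. Indeed, suppose that $p$ is of smaller order while the expected size of the random set tends to infinity. Then a.a.s.\ the copies of $F$, or of a subhypergraph attaining $m_u(H)$, are far fewer than the elements of the random set. All of them can be destroyed by deleting a vanishing proportion of the elements.

To prove Theorem~\ref{t:main}, we cut $X$ into boundedly many slices and replace the random part of one slice at a time by the whole slice. The new labels are chosen with the help of a small sample. Slicing and sampling of this kind come from algorithms for dense constraint satisfaction problems, in particular from Goldreich, Goldwasser and Ron~\cite{GGR}; see also~\cite{AKK,BHHS}. The sample plays a role similar to that of a fingerprint in the container method, and the gradual passage from sparse to dense is reminiscent of~\cite{CFZ}.

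The main obstacle is that the sample has too many labellings for a union bound. We overcome it by counting only how these labellings act on the random set itself. For this we use Warren's theorem, in the manner of Goldberg and Jerrum~\cite{GJ}.

\subsection*{Organisation}
In Section~\ref{s:main} we state the lemma that fills one slice and deduce Theorem~\ref{t:main} from it. That lemma is proved in Section~\ref{s:slice}. The applications are derived in Section~\ref{s:app}, and Section~\ref{s:end} discusses other sets of labels and some open problems.

\section{Proof of the main result}\label{s:main}

\subsection{The idea for finitely many labels}
This subsection serves only as motivation. Let $S\subseteq X$ be a slice that no tuple meets twice, and fix the labels outside $S$. Then the profile is a sum of separate contributions from the elements of $S\cap X_p$.

The contribution of $x$, as a function of its label, can be estimated from a bounded number of random tuples through $x$. Since $p\ge Cq$, these tuples can be found, for most $x\in S$ at once, among those whose other entries lie in one random set $Y$ that is much smaller than $X_p$. A labelling of $Y$ thus gives every $x\in S$ a \emph{type}, namely the finite list of estimated contributions that $x$ is able to make.

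With $r$ labels there are only $r^{|Y|}$ labellings of $Y$. For all of them simultaneously, $S\cap X_p$ contains about the right share of each type. We may then label all of $S$ by imitating $S\cap X_p$ within each type.

For unrestricted colourings this union bound would cost a factor $\log|X|$ in the density. However, a labelling of $Y$ has only $d|Y|$ real parameters. On a set of $s$ elements the types can therefore be arranged in only $(O(1+s/|Y|))^{d|Y|}$ ways. By symmetrisation it is enough to take $s$ of order $p|X|$, and then the logarithm disappears.

\subsection{Filling the slices one at a time}
In the rest of this section and in the next we write $n=|X|$, and we allow $\nu$ to have total mass less than one. For a vector of weights $\xi\in[0,\infty)^X$ and a labelling $\sigma$ of $X$ put
\[
\Lambda_\xi(\sigma)=\sum_\bx\nu(\bx)\Big(\prod_{z\in\bx}\xi_z\Big)\be_{f_\bx(\sigma)},
\qquad
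\Delta_\nu(\xi,\xi')=\max_\sigma\min_{\sigma'}\|\Lambda_\xi(\sigma)-\Lambda_{\xi'}(\sigma')\|_1.
\]
The extrema exist because only finitely many profiles occur. The function $\Delta_\nu$ need not be symmetric, but it satisfies the triangle inequality. The weighted degree of $x\in X$ is
\[
W_x(\xi)=\sum_{\bx\ni x}\nu(\bx)\prod_{z\in\bx\setminus\{x\}}\xi_z,
\]
and we set $\nu_x=\nu(\{\bx\colon x\in\bx\})$. The codegree hypothesis is used only through the following estimate.

\begin{lemma}\label{l:moment}
Let $\nu$ be $(K,q)$-spread and let $p_0\ge q$. Suppose that the weights $\xi_z$ are independent, with $\xi_z=1/p_z$ with probability $p_z$ and $\xi_z=0$ otherwise, where $p_0\le p_z\le1$. Then $\EE W_x(\xi)=\nu_x$,
\[
\Var W_x(\xi)\le 2^kK\,\frac{q}{p_0}\cdot\frac{\nu_x}{n},
\qquad\text{and}\qquad
\EE W_x(\xi)^2\le2^{k+1}K\,\frac{\nu_x}{n}.
\]
\end{lemma}

\begin{proof}
The mean is clear. Consider tuples $\bx,\bx'$ through $x$ and put $J=(\bx\cap\bx')\setminus\{x\}$. The two corresponding products of weights are independent if $J$ is empty, and their covariance is at most $p_0^{-|J|}$ otherwise. For fixed $\bx$ and $J$, the tuples $\bx'\supseteq J\cup\{x\}$ have measure at most $Kq^{|J|}/n$. Summing over $\bx$ and over the fewer than $2^k$ non-empty sets $J$ gives the variance bound. The last inequality follows because $\nu_x\le K/n$.
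\end{proof}

The next lemma is the heart of the proof. In it, $X^-$ is the part of $X$ that has already been filled.

\begin{lemma}\label{l:slice}
For all $k,d,m,D\in\NN$, $K\ge1$ and $\eta>0$ there is $C_0$ such that the following holds for every $(K,q)$-spread $\nu$, every $(d,m,D)$-test, and every $p\le1$ with $p\ge C_0q$ and $pn\ge C_0$.

Let $X=X^-\cup S\cup X^+$ be a partition such that every tuple in the support of $\nu$ has at most one entry in $S$. Put $\xi_z=1$ for $z\in X^-$ and $\xi_z=\ind[z\in X_p]/p$ for $z\in S\cup X^+$. Obtain $\xi'$ from $\xi$ by setting all weights on $S$ equal to $1$. Then $\EE\,\Delta_\nu(\xi,\xi')\le\eta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix an integer $r\ge4k^2/\eps$ and let $C_0$ be given by Lemma~\ref{l:slice} for $\eta=\eps/(4r)$. Put $C=\max\{1,\,C_0,\,2^{k+3}kK/\eps^2\}$. We may assume $pn\ge C$, since otherwise there is nothing to prove.

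Under a uniformly random partition $X=S_1\cup\dots\cup S_r$, a fixed tuple has two entries in the same part with probability at most $\binom k2/r\le\eps/8$. Fix a partition for which these tuples have measure at most $\eps/8$, and let $\nu'$ be the restriction of $\nu$ to the remaining tuples.

For $0\le i\le r$ let $\xi^i_z=1$ if $z\in S_1\cup\dots\cup S_i$, and let $\xi^i_z=\ind[z\in X_p]/p$ otherwise. We have to bound $Z=\Delta_\nu(\xi^0,\xi^r)$. By the triangle inequality,
\[
Z\le\sum_{i=1}^r\Delta_{\nu'}(\xi^{i-1},\xi^i)+\sum_\bx\big(\nu(\bx)-\nu'(\bx)\big)\Big(1+\prod_{z\in\bx}\xi^0_z\Big).
\]
Lemma~\ref{l:slice} applies to each term of the first sum, so $\EE Z\le r\eta+\eps/4=\eps/2$.

Adding or removing one element $x$ of $X_p$ moves every profile $\Lambda_{\xi^0}(\sigma)$ by at most $W_x(\xi^0)/p$ in the $\ell^1$-norm. Hence it changes $Z$ by at most this amount. The Efron--Stein inequality~\cite{BLM} bounds the variance of a function of independent variables by the sum of its expected conditional variances in the single variables. With Lemma~\ref{l:moment} and $\sum_x\nu_x\le k$ it gives
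\[
\Var Z\le\sum_{x\in X}p(1-p)\,\frac{\EE W_x(\xi^0)^2}{p^2}\le\frac{2^{k+1}kK}{pn}.
\]
By Chebyshev's inequality, $Z>\eps$ has probability at most $C/(pn)$.
\end{proof}

\section{Filling a single slice}\label{s:slice}

\subsection{Sign patterns and uniform convergence}
We need three standard results. The first is Warren's theorem~\cite{W}, in the form that allows the sign $0$ (see~\cite{GJ}). It is usually stated for $s\ge v$ with the bound $(8eDs/v)^v$; for smaller $s$ one adds dummy polynomials.

\begin{lemma}\label{l:warren}
Let $v,D\ge1$. Any $s$ real polynomials of degree at most $D$ in $v$ variables attain at most $\big(8eD(1+s/v)\big)^v$ sign vectors.\qed
\end{lemma}

The second is the Tarski--Seidenberg theorem with uniform bounds (see~\cite{BPR}).

\begin{lemma}\label{l:tarski}
For all $s,D$ there is $D'$ such that the following holds. If the indicator function of a subset of $\RR^s$ has complexity at most $D$, then the indicator function of any coordinate projection of this set has complexity at most $D'$.\qed
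\end{lemma}

The third is a form of the Vapnik--Chervonenkis inequality.

\begin{lemma}\label{l:vc}
Let $\zeta_1,\dots,\zeta_N$ be independent random variables with finite ranges, and let $\mathcal H$ be a finite family of $N$-tuples $h=(h_1,\dots,h_N)$ of real functions. Let $M$ be the number of distinct vectors $(h_i(\zeta_i))_{i\le N}$ with $h\in\mathcal H$, and let $\rho$ be the largest of their Euclidean norms. Then
\[
\EE\max_{h\in\mathcal H}\Big|\sum_i\big(h_i(\zeta_i)-\EE h_i(\zeta_i)\big)\Big|\le2\sqrt{2\,\EE\rho^2\cdot\EE\log(2M)}.
\]
\end{lemma}

\begin{proof}
By symmetrisation, the left side is at most $2\EE\max_h|\sum_i\epsilon_ih_i(\zeta_i)|$, where the $\epsilon_i$ are independent uniform signs. Given the $\zeta_i$, the maximal inequality for sub-Gaussian variables bounds the expected maximum by $\rho\sqrt{2\log(2M)}$. Both facts can be found in~\cite{BLM}. Now apply the Cauchy--Schwarz inequality.
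\end{proof}

\subsection{Proof of Lemma~\ref{l:slice}}
Given $k,d,m,D,K$ and $\eta$, we choose a large integer $L$, then a small $\tau\in(0,1)$, and finally a large $C_0\ge1/\tau$.

For $x\in S$ write $W_x=W_x(\xi)$. No tuple meets $S$ twice, so $W_x$ depends only on the weights outside $S$, and $\sum_{x\in S}\nu_x\le1$. Lemma~\ref{l:moment} gives
\begin{equation}\label{e:second}
\sum_{x\in S}\EE W_x\le1
\qquad\text{and}\qquad
\sum_{x\in S}\EE W_x^2\le\frac{2^{k+1}K}{n}.
\end{equation}
If $W_x>0$, let $\mu_x$ be the probability distribution on the tuples through $x$ given by
\[
W_x\,\mu_x(\bx)=\nu(\bx)\prod_{z\in\bx\setminus\{x\}}\xi_z.
\]
Write $f_\bx(\sigma,a)$ for the pattern of $\bx$ when $x$ has the label $a\in\RR^d$ and the other entries are labelled by $\sigma$. Put
\[
g_x(\sigma,a)=\sum_{\bx\ni x}\mu_x(\bx)\,\be_{f_\bx(\sigma,a)},
\]
and put $g_x=\be_1$ if $W_x=0$. Whenever $\sigma'$ agrees with $\sigma$ outside $S$, the tuples avoiding $S$ contribute equally to the two profiles, so
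\begin{equation}\label{e:difference}
\Lambda_\xi(\sigma)-\Lambda_{\xi'}(\sigma')
=\sum_{x\in S}W_x\Big(\xi_x\,g_x\big(\sigma,\sigma(x)\big)-g_x\big(\sigma,\sigma'(x)\big)\Big).
\end{equation}

\subsubsection*{The sample}
Given $X_p$, choose independent sets $Y_1,\dots,Y_L\subseteq X\setminus S$ by putting each $z$ into $Y_l$ independently with probability $\tau p\,\xi_z$. This probability is at most one. Without the conditioning, each $Y_l$ is distributed as $(X\setminus S)_{\tau p}$. Let $Y=Y_1\cup\dots\cup Y_L$.

For $x\in S$, $l\in[L]$ and $\bx\ni x$ put
\[
T_{l}(\bx)=\nu(\bx)\prod_{z\in\bx\setminus\{x\}}\frac{\ind[z\in Y_l]}{\tau p}
\qquad\text{and}\qquad
W_{x,l}=\sum_{\bx\ni x}T_{l}(\bx).
\]
Then $\EE[T_{l}(\bx)\mid X_p]=W_x\mu_x(\bx)$ and $\EE[W_{x,l}\mid X_p]=W_x$.

Given the sets $Y_l$, choose tuples $\bx_{x,l}$ independently, where $\bx_{x,l}$ equals $\bx\ni x$ with probability $T_{l}(\bx)/W_{x,l}$. If $W_{x,l}=0$, let $\bx_{x,l}$ be a dummy symbol whose pattern is always $1$. We call the sets $Y_l$ together with the tuples $\bx_{x,l}$ the \emph{sample}. The sample and the weights outside $S$ are jointly independent of $S\cap X_p$.

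All entries of $\bx_{x,l}$ other than $x$ lie in $Y$. So for every labelling $y$ of $Y$ we may define
\[
\hat g_x(y,a)=\frac1L\sum_{l=1}^L\be_{f_{\bx_{x,l}}(y,a)}.
\]
This vector belongs to the finite set $\cV$ of probability vectors in $\frac1L\ZZ^m$. The \emph{type} of $x$ under $y$ is the non-empty set
\[
A_x(y)=\{\hat g_x(y,a)\colon a\in\RR^d\}\subseteq\cV.
\]

For each outcome of $X_p$, fix a labelling $\sigma$ that attains the maximum in the definition of $\Delta_\nu(\xi,\xi')$. It is chosen before the sample is drawn. Our first claim says that the sample estimates $g_x$ well for all possible labels of $x$.

\begin{claim}\label{c:estimate}
The random variable
\[
E_1=\sum_{x\in S}(\xi_x+1)\,W_x\max_{a\in\RR^d}\big\|\hat g_x(\sigma|_Y,a)-g_x(\sigma,a)\big\|_1
\]
satisfies $\EE E_1\le\eta/3$.
\end{claim}

\begin{proof}
Condition on $X_p$, which fixes $\sigma$, and consider $x\in S$ with $W_x>0$. The tuples $\bx_{x,1},\dots,\bx_{x,L}$ are now independent with a common law $\tilde\mu_x$. For a genuine tuple $\bx$ we have
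\[
W_x\big(\tilde\mu_x(\bx)-\mu_x(\bx)\big)
=\EE\Big[\ind[W_{x,1}>0]\;T_1(\bx)\Big(\frac{W_x}{W_{x,1}}-1\Big)\,\Big|\,X_p\Big],
\]
and the dummy symbol has the probability of the event $W_{x,1}=0$. Summing absolute values gives
\begin{equation}\label{e:bias}
W_x\|\tilde\mu_x-\mu_x\|_1\le\EE\big[|W_x-W_{x,1}|\,\big|\,X_p\big].
\end{equation}

For any $L$ tuples through $x$, their patterns are determined by the signs of at most $DL$ polynomials of degree at most $D$ in the $d$ coordinates of $a$. By Lemma~\ref{l:warren}, at most $M_L=(8eD(1+DL))^d$ sequences of patterns occur as $a$ varies. We apply Lemma~\ref{l:vc}, with $\rho^2\le1/L$, to each of the $m$ coordinates of $\hat g_x$. It shows that the expected maximum over $a$ of the $\ell^1$-distance between $\hat g_x(\sigma|_Y,a)$ and its mean is at most
\[
\delta_L=2m\sqrt{2\log(2M_L)/L}.
\]
For every $a$, this mean is within $\|\tilde\mu_x-\mu_x\|_1$ of $g_x(\sigma,a)$. By~\eqref{e:bias},
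\[
\EE[E_1\mid X_p]\le\sum_{x\in S}(\xi_x+1)\Big(\delta_LW_x+\EE\big[|W_x-W_{x,1}|\,\big|\,X_p\big]\Big).
\]
The second factor in each summand depends only on the weights outside $S$, and $\EE(\xi_x+1)=2$.

Since $W_x$ is a conditional expectation of $W_{x,1}$, Lemma~\ref{l:moment} with $p_0=\tau p\ge q$ yields
\[
\EE(W_x-W_{x,1})^2\le\Var W_{x,1}\le\frac{2^kK}{\tau C_0}\cdot\frac{\nu_x}{n}.
\]
Using~\eqref{e:second} and $\sum_{x\in S}\sqrt{\nu_x/n}\le1$, we conclude that
\[
\EE E_1\le2\delta_L+2\sqrt{2^kK/(\tau C_0)}.
\]
This is at most $\eta/3$ by the choice of $L$ and $C_0$.
\end{proof}

The labelling $\sigma|_Y$ may depend on $S\cap X_p$ in an arbitrary way. The second claim therefore treats all labellings of $Y$ at once.

\begin{claim}\label{c:types}
The random variable
\[
E_2=\sum_{A\subseteq\cV}\ \max_{y\colon Y\to\RR^d}\ \Big|\sum_{x\in S\colon A_x(y)=A}(\xi_x-1)\,W_x\Big|
\]
satisfies $\EE E_2\le\eta/3$.
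\end{claim}

\begin{proof}
Condition on the sample and on the weights outside $S$. The numbers $W_x$ and the maps $y\mapsto A_x(y)$ are now fixed. The variables $\xi_x$ with $x\in S$ remain independent and have mean one.

For $w\in\cV$, the condition $\hat g_x(y,a)=w$ involves at most $Lkd$ coordinates of $(y,a)$ and is determined by the signs of at most $DL$ polynomials of degree at most $D$. We project away $a$ by Lemma~\ref{l:tarski}, for each $w\in\cV$. It follows that $y\mapsto A_x(y)$ has complexity at most $D'$, where $D'\ge1$ depends only on $k,d,m,D$ and $L$. In particular, $D'$ does not depend on $\tau$.

Fix $A\subseteq\cV$ and apply Lemma~\ref{l:vc} to the vectors
\[
\big(\xi_xW_x\ind[A_x(y)=A]\big)_{x\in S},\qquad y\colon Y\to\RR^d.
\]
Only the coordinates in $S\cap X_p$ can be non-zero. Hence such a vector is determined by the signs of at most $D'|X_p|$ polynomials of degree at most $D'$. We regard these as polynomials in $v=d|Y|+1$ variables, one of them a dummy. With $c=16eD'$, Lemma~\ref{l:warren} gives
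\[
\log(2M)\le\Phi(v,|X_p|),\qquad\text{where}\quad\Phi(v,s)=v\log\big(c(1+cs/v)\big).
\]

We now average over the conditioning as well. The function $\Phi$ is concave and increasing in both variables. Moreover, $\EE v\le dL\tau pn+1\le\beta pn$ for $\beta=2dL\tau$, because $\tau pn\ge1$. Jensen's inequality yields
\[
\EE\log(2M)\le\beta pn\log\big(c(1+c/\beta)\big).
\]
On the other hand,~\eqref{e:second} gives
\[
\EE\rho^2\le\sum_{x\in S}\EE\xi_x^2\cdot\EE W_x^2\le\frac{2^{k+1}K}{pn}.
\]
By the Cauchy--Schwarz inequality, the bound of Lemma~\ref{l:vc} remains valid with these unconditional expectations. The factors $pn$ cancel, and summing over $A$ we obtain
\[
\EE E_2\le2^{|\cV|+1}\sqrt{2^{k+2}K\beta\log\big(c(1+c/\beta)\big)}.
\]
For fixed $L$ the right side tends to zero with $\tau$, so it is at most $\eta/3$.
\end{proof}

\subsubsection*{The new labels}
Fix an outcome of $X_p$ and of the sample. Put $y=\sigma|_Y$ and $W_{\max}=\max_{x\in S}W_x$; we may assume that $S$ is non-empty. For a non-empty set $A\subseteq\cV$ let $S_A=\{x\in S\colon A_x(y)=A\}$, and for $w\in A$ define
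\[
\alpha_{A,w}=\sum_{\substack{x\in S_A\\ \hat g_x(y,\sigma(x))=w}}\xi_xW_x,
\qquad
\alpha_A=\sum_{w\in A}\alpha_{A,w}=\sum_{x\in S_A}\xi_xW_x,
\qquad
\gamma_A=\sum_{x\in S_A}W_x.
\]

List the elements of $S_A$ in any order and cut the list into consecutive blocks $S_{A,w}$, one for each $w\in A$. If $\alpha_A>0$, we can choose the cuts so that the weight $\gamma_{A,w}=\sum_{x\in S_{A,w}}W_x$ is within $W_{\max}$ of $\gamma_A\alpha_{A,w}/\alpha_A$ for every $w$. If $\alpha_A=0$, we cut arbitrarily. In both cases
\begin{equation}\label{e:match}
\sum_{w\in A}|\alpha_{A,w}-\gamma_{A,w}|\le|\alpha_A-\gamma_A|+|\cV|\,W_{\max}.
\end{equation}

By the definition of types, each $x\in S_{A,w}$ has a label $\sigma'(x)$ with $\hat g_x(y,\sigma'(x))=w$. Outside $S$ let $\sigma'=\sigma$. Replacing $g_x(\sigma,\cdot)$ by $\hat g_x(y,\cdot)$ in~\eqref{e:difference} costs at most $E_1$ in the $\ell^1$-norm, and it turns the right side into
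\[
\sum_A\sum_{w\in A}(\alpha_{A,w}-\gamma_{A,w})\,w.
\]
Every $w\in\cV$ has norm one. So~\eqref{e:match} and the choice of $\sigma$ give
\[
\Delta_\nu(\xi,\xi')\le\|\Lambda_\xi(\sigma)-\Lambda_{\xi'}(\sigma')\|_1\le E_1+E_2+2^{|\cV|}|\cV|\,W_{\max}.
\]
Finally, $\EE W_{\max}\le\sqrt{2^{k+1}K/n}$ by~\eqref{e:second}, and $n\ge pn\ge C_0$. For large $C_0$, the last term therefore has expectation at most $\eta/3$. Together with Claims~\ref{c:estimate} and~\ref{c:types}, this proves Lemma~\ref{l:slice}.\qed

\section{Unavoidable patterns in random hypergraphs and grids}\label{s:app}

Both applications use the same construction. Let $\nu_0$ be a probability measure on $k$-tuples, where $k\ge2$, and let $\cP\subseteq(\RR^d)^k$ be semialgebraic. Let $\nu$ be the average of $\nu_0$ and the uniform measure on the $1$-tuples.

We use labels in $\RR^{d+1}$. An element is \emph{marked} if the last coordinate of its label is non-zero. A $k$-tuple is \emph{good} if all its entries are marked and the first $d$ coordinates of their labels form a point of $\cP$. The test has three patterns: marked $1$-tuples, good $k$-tuples, and everything else. Applying Theorem~\ref{t:main} with $\eps/2$ in place of $\eps$ gives the following statement.

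\begin{lemma}\label{l:model}
For all $k$, $\cP$, $K$ and $\eps>0$ there is $C$ such that the following holds with probability at least $1-C/(p|X|)$, provided that $\nu_0$ is $(K,q)$-spread and $p\ge Cq$. Suppose that $A\subseteq X_p$ has a labelling in which no tuple $\bx\subseteq A$ from the support of $\nu_0$ has its labels in $\cP$. Then $X$ has a labelling in which the proportion of marked elements is at least $|A|/(p|X|)-\eps$ and the good tuples have $\nu_0$-measure at most $\eps$.
\end{lemma}

\begin{proof}
Extend the labelling to $X_p$, marking exactly the elements of $A$. The first two coordinates of its profile are $|A|/(2p|X|)$ and $0$. Take the dense model.
\end{proof}

\subsection{Hypergraphs}

\begin{proof}[Proof of Theorem~\ref{t:hyper}]
Let $X$ be the set of $u$-subsets of $[n]$, and put $v=v(H)$, $k=e(H)$ and $q=n^{-1/m_u(H)}$. Fix an enumeration of $E(H)$. Every $v$-subset of $[n]$ carries one ordered copy of $H$. Let $\nu_0$ be the law of the tuple of edges of this copy for a uniformly random $v$-subset.

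Suppose that a set $J$ of $j$ edges lies in some copy of $H$ and spans $s$ vertices. Then $s-u\ge(j-1)/m_u(H)$. Hence the tuples containing $J$ have measure $O(n^{-s})=O(q^{j-1}/|X|)$, and $\nu_0$ is $(K,q)$-spread for some $K=K(H)$. As two edges of $H$ intersect, $m_u(H)\ge1/(u-1)$, and so $p|X|\to\infty$.

Let $N$ witness that $\cP$ is unavoidable. Put $\delta=1/\big(4\binom Nu\big)$ and fix a positive $\eps<\min\{\delta,\,1/(2\binom Nv)\}$. Assume that the conclusion of Lemma~\ref{l:model} holds and that some $G$ and some labelling violate the theorem. We obtain a labelling of $X$ in which at most a $2\delta$-fraction of the edges are unmarked and at most an $\eps$-fraction of the $v$-sets carry a good copy of $H$.

A random $N$-subset of $[n]$ then spans only marked edges with probability at least $1-2\delta\binom Nu=1/2$. In that case it contains a good copy of $H$. So a random $v$-set carries a good copy with probability at least $1/(2\binom Nv)>\eps$, a contradiction.
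\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:canon}]
Take $d=2$. Let $\cP$ consist of the labellings $(\varphi,\lambda)$ of $E(H)$ for which $\varphi$ is a canonical colouring, and $\lambda$ either takes some value twice or induces a canonical ordering. This set is semialgebraic.

To see that it is unavoidable, take any labelling of a large complete hypergraph and break the ties of $\lambda$ arbitrarily. Apply parts (a) and (b) of Theorem~\ref{t:dense} in turn. The resulting copy of $H$ has its labels in $\cP$.

Now encode the given colouring of $G^{(u)}(n,p)$ by $\varphi$ and the given ordering by an injective map $\lambda$. Apply Theorem~\ref{t:hyper} to the whole random hypergraph, which a.a.s.\ has enough edges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:folkman}]
The ratio $\big(\binom ju-1\big)/(j-u)$ is strictly increasing in $j>u$, so $m_u(K_\ell^{(u)})$ is its value at $j=\ell$. Take $p=Cn^{-1/m_u(K_\ell^{(u)})}$ with $C$ as in Theorem~\ref{t:hyper}. For $u<j<\ell$, the expected number of pairs of copies of $K_\ell^{(u)}$ that share exactly $j$ vertices is
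\[
O\Big(n^{2\ell-j}p^{2\binom\ell u-\binom ju}\Big)
=O\Big(\frac{pn^u}{n^{j-u}p^{\binom ju-1}}\Big)=o(pn^u).
\]
Delete one edge from each such pair. A.a.s.\ at least $(1-\delta)p\binom nu$ edges remain, and Theorem~\ref{t:hyper} applies.
\end{proof}

\subsection{Grids}

\begin{proof}[Proof of Theorem~\ref{t:grid}]
We may assume $\alpha\le1$. Let $X=[n]^t$ and $q=n^{-1/(k-1)}$. Let $\nu_0$ be uniform on the $\Theta(n^{t+1})$ homothetic copies of $F$ in $X$, listed according to a fixed enumeration of $F$. One point lies in $O(n)$ copies, and two points lie in $O(1)$ copies. Since $q^{j-1}\ge1/n$ for $j\le k$, the system is $(K,q)$-spread for some $K=K(F)$. Also $p|X|\to\infty$.

By Lemma~\ref{l:model}, it suffices to show that every labelling of $X$ with at least $\alpha n^t/2$ marked points has $\Omega(n^{t+1})$ good copies of $F$, where the implied constant depends only on $\alpha$, $F$ and $\cP$.

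Let $N$ witness that $\cP$ is unavoidable. By the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FK}, there is $M$ such that every subset of $[M]^t$ of density at least $\alpha/8$ contains a homothetic copy of $[N]^t$.

Fix a positive integer $h\le\alpha n/(4tM)$, and choose $z$ uniformly subject to $z+h[M]^t\subseteq X$. Each point of this random grid is uniformly distributed on a box that omits at most an $\alpha/4$-fraction of $X$. It is therefore marked with probability at least $\alpha/4$. Hence, with probability at least $\alpha/8$, at least an $\alpha/8$-fraction of the grid is marked. In that case the grid contains a fully marked homothetic copy of $[N]^t$, and thus a good copy of $F$.

This gives $\Omega(n^{t+1})$ pairs $(z,h)$ whose grid contains a good copy of $F$. A copy of $F$ and its preimage in $[M]^t$ together determine $(z,h)$, so each copy is counted only boundedly often. The first assertion follows.

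For the last assertion take $d=1$ and let $\cP$ be the set of canonical colourings of $F$. It is semialgebraic, and it is unavoidable by Theorem~\ref{t:dense}(c).
\end{proof}

\section{Concluding remarks}\label{s:end}

\subsection{Other sets of labels}
The real numbers enter the proof only through Lemmata~\ref{l:warren} and~\ref{l:tarski}. Theorem~\ref{t:main} therefore also holds over any algebraically closed field, for tests determined by the vanishing of boundedly many polynomials of bounded degree. In that setting, $s$ polynomials of degree at most $D$ in $v$ variables have at most $\binom{sD+v}{v}$ zero patterns~\cite{RBG}, and quantifier elimination for algebraically closed fields replaces Lemma~\ref{l:tarski}.

Some restriction on the tests is necessary. Label the edges of a graph by vertices of the countable random graph, which contains every finite graph as an induced subgraph. For each $K_4$, count how many of its four pairs $\{xy,xz\}$ with $x<y<z$ receive adjacent labels. By Ramsey's theorem for triples and averaging, this count is $0$ or $4$ for a positive proportion of the copies of $K_4$ in any labelling of $K_n$.

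In $G(n,p)$ with $p=Cn^{-2/5}$, however, there are a.a.s.\ $\Theta(n^{8/5})$ copies of $K_4$, while the expected number of pairs of copies sharing three vertices is $O(n^{7/5})$. So almost all copies can be given the count $1$, for every fixed $C$. It would be interesting to characterise the relations for which transference holds.

\subsection{Thresholds}
The lower bounds given in the introduction concern the robust properties in Theorems~\ref{t:hyper} and~\ref{t:grid}, where elements may be deleted. We do not determine the thresholds for the plain properties. These can be lower because of small dense configurations, as Kam\v{c}ev and Schacht~\cite{KS} observed for canonical triangles.

Our argument also relies on the labelled objects being selected independently. It does not apply to arbitrary colourings of the triangles of $G(n,p)$, and it gives no information about deterministic pseudorandom sets. Both extensions seem worth pursuing.

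\begin{thebibliography}{99}

\bibitem{ABLM} P.~Allen, J.~B\"ottcher, J.~Lada, and D.~Mergoni Cecchelli, \emph{A generalised transference principle}, arXiv:2608.17982.

\bibitem{AKMM1} J.~D. Alvarado, Y.~Kohayakawa, P.~Morris, and G.~O. Mota, \emph{A canonical Ramsey theorem with list constraints in random (hyper-)graphs}, arXiv:2304.01846.

\bibitem{AKMM2} J.~D. Alvarado, Y.~Kohayakawa, P.~Morris, and G.~O. Mota, \emph{A canonical Ramsey theorem for even cycles in random graphs}, arXiv:2411.14566.

\bibitem{AKMMO} J.~D. Alvarado, Y.~Kohayakawa, P.~Morris, G.~O. Mota, and M.~Ortega, \emph{A sparse canonical van der Waerden theorem}, arXiv:2510.03084.

\bibitem{AKK} S.~Arora, D.~Karger, and M.~Karpinski, \emph{Polynomial time approximation schemes for dense instances of NP-hard problems}, J. Comput. System Sci. \textbf{58} (1999), 193--210.

\bibitem{ABRRSS} M.~Az\'ocar Carvajal, A.~Basu, C.~Reiher, V.~R\"odl, G.~Santos, and M.~Schacht, \emph{Canonical Ramsey theorem for graphs with clean intersections}, arXiv:2606.16955.

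\bibitem{BMS} J.~Balogh, R.~Morris, and W.~Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. \textbf{28} (2015), 669--709.

\bibitem{BHHS} B.~Barak, M.~Hardt, T.~Holenstein, and D.~Steurer, \emph{Subsampling mathematical relaxations and average-case complexity}, Proc. 22nd ACM--SIAM Symposium on Discrete Algorithms, 2011.

\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy, \emph{Algorithms in real algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

\bibitem{CFZ} D.~Conlon, J.~Fox, and Y.~Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015), 733--762.

\bibitem{CG} D.~Conlon and W.~T. Gowers, \emph{Combinatorial theorems in sparse random sets}, Ann. of Math. (2) \textbf{184} (2016), 367--454.

\bibitem{DGPV} W.~Deuber, R.~L. Graham, H.~J. Pr\"omel, and B.~Voigt, \emph{A canonical partition theorem for equivalence relations on $\ZZ^t$}, J. Combin. Theory Ser. A \textbf{34} (1983), 331--339.

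\bibitem{ER} P.~Erd\H os and R.~Rado, \emph{A combinatorial theorem}, J. London Math. Soc. \textbf{25} (1950), 249--255.

\bibitem{FRS} E.~Friedgut, V.~R\"odl, and M.~Schacht, \emph{Ramsey properties of random discrete structures}, Random Structures Algorithms \textbf{37} (2010), 407--436.

\bibitem{FK} H.~Furstenberg and Y.~Katznelson, \emph{An ergodic Szemer\'edi theorem for commuting transformations}, J. Analyse Math. \textbf{34} (1978), 275--291.

\bibitem{GJ} P.~W. Goldberg and M.~R. Jerrum, \emph{Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers}, Machine Learning \textbf{18} (1995), 131--148.

\bibitem{GGR} O.~Goldreich, S.~Goldwasser, and D.~Ron, \emph{Property testing and its connection to learning and approximation}, J. ACM \textbf{45} (1998), 653--750.

\bibitem{KS} N.~Kam\v{c}ev and M.~Schacht, \emph{Canonical colourings in random graphs}, arXiv:2303.11206.

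\bibitem{LWWY} Z.~Lou, G.~Wang, M.~Wu, and Z.~Yan, \emph{Extensions and canonical Rado thresholds}, arXiv:2610.37053.

\bibitem{NPRV} J.~Ne\v set\v ril, H.~J. Pr\"omel, V.~R\"odl, and B.~Voigt, \emph{Canonizing ordering theorems for Hales Jewett structures}, J. Combin. Theory Ser. A \textbf{40} (1985), 394--408.

\bibitem{RRSSS} C.~Reiher, V.~R\"odl, M.~Sales, K.~Sames, and M.~Schacht, \emph{On quantitative aspects of a canonisation theorem for edge-orderings}, J. London Math. Soc. (2) \textbf{106} (2022), 2773--2803.

\bibitem{RR} V.~R\"odl and A.~Ruci\'nski, \emph{Threshold functions for Ramsey properties}, J. Amer. Math. Soc. \textbf{8} (1995), 917--942.

\bibitem{RBG} L.~R\'onyai, L.~Babai, and M.~K. Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. \textbf{14} (2001), 717--735.

\bibitem{ST} D.~Saxton and A.~Thomason, \emph{Hypergraph containers}, Invent. Math. \textbf{201} (2015), 925--992.

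\bibitem{S} M.~Schacht, \emph{Extremal results for random discrete structures}, Ann. of Math. (2) \textbf{184} (2016), 333--365.

\bibitem{W} H.~E. Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans. Amer. Math. Soc. \textbf{133} (1968), 167--178.

\end{thebibliography}

\end{document}
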